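# Random-matrix statistics for the generator of a random walk among random conductances in a growing box

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the generator of the random walk among i.i.d., uniformly elliptic, non-constant conductances in a box of side $n$ in $\mathbb Z^d$, $d\ge2$, with periodic or Bloch boundary conditions. Its lowest eigenvalues are known to homogenise. We show that, on the scale of the mean level spacing, the spectrum undergoes a transition at the eigenvalue of index $n^{d/2}$, the square root of the volume.

Near index $n^\alpha$ with $\alpha<d/2$, the eigenvalues are asymptotically deterministic. For $d/2<\alpha<d/2+1/2000$, their local statistics converge to those of the Gaussian orthogonal or unitary ensemble, and the eigenfunctions spread over polynomially many plane waves. In $d=2$ this holds for every fixed Bloch phase and most energies; in particular, the Markov generator on the two-dimensional torus has GOE statistics there. In $d\ge3$ it holds for every energy and most phases. The law of the conductances does not depend on $n$, may have any ellipticity contrast, and need not have a density.

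## 1. Introduction and main results

The long-time behaviour of a motion in a random medium is governed by the bottom of the spectrum of a random operator. König and Wolff [KW] single out two such operators, the Anderson Hamiltonian and the generator of the *random walk among random conductances (RWRC)*. For the first, the extreme eigenfunctions localise, and Poisson statistics are known for important classes of potentials [BK]. For the second, if the conductances are uniformly elliptic, the lowest eigenfunctions fill the whole box and the lowest eigenvalues are asymptotically those of a deterministic Laplacian. This *spectral homogenisation* is the basis of the quenched large-deviation principle in [KW].

Homogenisation cannot describe individual eigenvalues arbitrarily far up in the spectrum. Extended states of a disordered system are expected to obey the level statistics of random matrices, and this is seen numerically for the conductance model [SDG]. We ask where the deterministic description ends, and whether random-matrix statistics really take over at that point.

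We answer both questions. The deterministic description ends at the square root of the volume, and beyond that point we prove convergence to the Wigner–Dyson point processes. We are not aware of an earlier proof of Wigner–Dyson statistics for a nearest-neighbour random operator on a lattice of fixed dimension whose disorder law does not depend on the volume. Our range of indices is polynomial but narrow, and the energies tend to zero. We make no claim about fixed positive energies.

Sections 1.1 and 1.2 introduce the model, and Section 1.3 contains the results. Related work, heuristics and open problems follow in Sections 1.4–1.6.

### 1.1 The random conductance Laplacian in a box

Fix $d\ge2$ and $\lambda\in(0,1)$.

**Assumption 1.1.** *The conductances $a_b$, indexed by the nearest-neighbour bonds of $(\mathbb Z/n\mathbb Z)^d$, are i.i.d. Their law does not depend on $n$, is supported in $[\lambda,1/\lambda]$, and is not a point mass.*

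We write $\Pr$ and $\langle\cdot\rangle$ for probability and expectation, and extend $a$ periodically to $\mathbb Z^d$. For a bond $b=(x,x+\mathbf e_j)$ put $\nabla f(b)=f(x+\mathbf e_j)-f(x)$. The generator of the RWRC is $-H$, where
$$Hf(x)=\nabla^*a\nabla f(x)=\sum_{y\sim x}a_{xy}\,(f(x)-f(y)).$$
Given a *phase* $\theta\in[0,1)^d$, we let $H$ act on the functions with
$$f(x+nz)=e^{2\pi i\theta\cdot z}f(x),\qquad x,z\in\mathbb Z^d .$$
For $\theta=0$ this gives the walk on the torus. Sums over sites or bonds run over one period unless stated otherwise. We use the inner product $(f,g)=n^{-d}\sum\bar fg$ and its norm $\|\cdot\|$. The eigenvalues of $H$ are denoted by $E_1\le\dots\le E_{n^d}$.

Let $\phi\colon\mathbb Z^d\to\mathbb R^d$ be the periodic function with spatial mean zero for which $\psi(x)=x+\phi(x)$ satisfies $H\psi=0$. The number $c_n=\langle(\nabla\psi_1,a\nabla\psi_1)\rangle$ lies in $[\lambda,1/\lambda]$ and converges to the effective conductivity [CI].

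### 1.2 Spectral homogenisation and the local eigenvalue process

For every fixed index, the rescaled eigenvalues of $H$ with zero boundary condition converge to those of a constant multiple of the Laplacian [BD], [KW, Theorem 6.1]. This was extended to ergodic conductances under essentially optimal moment conditions in [FHS]; for heavier tails at zero the principal eigenfunction localises [F]. Gaussian fluctuations of simple eigenvalues of fixed index were obtained in the continuum in [Du]. We let the index grow like $n^\alpha$.

Fix $\alpha\in(0,d)$ and an energy $E\in I_n=[n^{-2+2\alpha/d},\,2n^{-2+2\alpha/d}]$. With $\omega_d$ the volume of the unit ball, put
$$k=\sqrt{E/c_n},\qquad \rho=\frac{kn}{2\pi},\qquad \nu=\frac d2\,\omega_d\rho^d\asymp n^\alpha,\qquad \sigma=n^{\alpha-d/2}.$$
The plane waves $e_p(x)=e^{ikp\cdot x}$, with $p\in\mathcal L=\rho^{-1}(\mathbb Z^d+\theta)$ and $kp\in[-\pi,\pi)^d$, form an orthonormal basis. Their homogenised energies $E|p|^2$ have mean spacing $E/\nu$ near $E$. Our main object is therefore the point process
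$$\mathcal N_n=\sum_j\delta_{s_j},\qquad s_j=\nu\,(E_j/E-1).$$

For arithmetic reasons we discard a small set of values of one parameter.

- If $d=2$, we fix $\theta$, and the parameter is $E\in I_n$. We put $\beta=1$ if $2\theta\in\mathbb Z^2$, and $\beta=2$ otherwise.
- If $d\ge3$, we fix any sequence of energies $E\in I_n$, and the parameter is $\theta\in[0,1)^d$. We put $\beta=2$.

An assertion holds *for most parameters* if there are deterministic sets of parameters, with relative Lebesgue measure tending to one, such that it holds along every sequence chosen from these sets.

For a finite point configuration, let $N(s)$ be the number of points below $s$. Two sequences of random configurations, with counting functions $N_n$ and $N'_n$, are *locally close* if, for every $\varepsilon>0$, with probability tending to one there is an integer $l$ such that
$$N_n(s-\varepsilon)\le N_n'(s)+l\le N_n(s+\varepsilon)\qquad\text{for all }|s|\le1/\varepsilon .$$
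This is an equivalence relation. Locally close sequences have the same limits in law for the vague topology.

### 1.3 The transition at the square root of the volume

Below the square root of the volume, the disorder is invisible even on the scale of single levels.

**Theorem 1.2 (Deterministic regime).** *Suppose that Assumption 1.1 holds and that $0<\alpha<d/2$. For most parameters there are deterministic numbers $D_p$, indexed by a finite subset of $\mathcal L$, with the following properties.*

*(i) $\mathcal N_n$ and $\sum_p\delta_{D_p}$ are locally close.*

*(ii) For every $\varepsilon>0$, with probability tending to one, each normalised eigenfunction with $|s_j|\le1/\varepsilon$ is within distance $\varepsilon$ of the span of $\{e_p\colon|D_p-s_j|\le\varepsilon\}$.*

*In $d=2$ one may take $D_p=\nu(|p|^2-1)$.*

Let $\mathrm{Sine}_1$ and $\mathrm{Sine}_2$ be the bulk limit processes of the GOE and the GUE, normalised to intensity one. The following is our main result.

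**Theorem 1.3 (Wigner–Dyson regime).** *Suppose that Assumption 1.1 holds and that $d/2<\alpha<d/2+1/2000$. Then, for most parameters:*

*(i) $\mathcal N_n$ converges in law to $\mathrm{Sine}_\beta$.*

*(ii) For every $\varepsilon>0$, with probability tending to one, each normalised eigenfunction $\varphi$ with $|s_j|\le1/\varepsilon$ satisfies*
$$\max_p|(e_p,\varphi)|^2\le n^{d-2\alpha+\varepsilon}.$$

The convergence in (i) is with respect to the conductances alone; we do not average over the energy or the phase. Together, the two theorems show that the exponent $d/2$ is sharp. It corresponds to energies $E\asymp1/n$ in every dimension. We have not optimised the number $1/2000$.

### 1.4 Related work

Wigner–Dyson universality is well understood for mean-field matrices [EY], and has been proved for band matrices whose band width diverges with the volume [YY, DYYY]. Valkó and Virág [VV] obtain GOE statistics for Anderson operators on long boxes with vanishing disorder. GOE statistics at fixed disorder were recently announced for the Anderson model on random regular graphs [O]. A crossover to random-matrix statistics in weakly disordered samples smaller than the mean free path is predicted in the physics literature [AG], and the broadening of finite-size phonon bands is analysed in [BL].

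Our proof borrows several ideas. Estimating correctors through their sensitivity to single conductances goes back to Naddaf and Spencer and to Gloria and Otto; see [GNO]. The Gaussian nature of coarse-grained conductances appears in [BSW, DGO]. The near-uniqueness of chords of a circle is the basis of Zygmund's theorem [Z], and the mean-square method for lattice points is classical [Ke]. Section 6 follows the strategy of a local law and a Gaussian component described in [EY]. The two substantial results that we use without proof are the Green function estimate of [MO] and the universality theorem of [LSY].

### 1.5 Heuristic derivation of Theorem 1.3

On large scales the conductivity looks like a constant plus a matrix-valued white noise. The matrix element of $H/E$ between $e_p$ and $e_q$ is then the Fourier coefficient of this noise at $k(q-p)$, which has size $n^{-d/2}$. In units of the level spacing its size is $\sigma$. For $\sigma\ll1$ the noise has no effect. For $\sigma\gg1$, the golden rule predicts that each plane wave mixes with about $\sigma^2$ others.

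These waves lie in a very thin shell around $|p|=1$. Typically all differences $q-p$ in such a shell are distinct, apart from the coincidences forced by time reversal. The matrix elements are then different Fourier coefficients of white noise, hence independent Gaussian variables. In this way a nearest-neighbour operator produces a full random matrix.

Three points need care. The disorder is not small, so the plane waves must be corrected non-perturbatively (Sections 2 and 3). The modes outside the shell shift the levels by many spacings (Section 5). Finally, the resulting Gaussian matrix has strongly correlated diagonal entries and possibly vanishing variances (Section 6).

### 1.6 Open problems

We expect Theorem 1.3(i) to hold for all $\alpha\in(d/2,d)$. In $d\ge3$ we expect GOE statistics for $\theta=0$; the main obstacle is the arithmetic input of Section 4. Zero boundary conditions would require an analysis of boundary layers. It would also be interesting to treat the degenerate conductances of [KW], and to identify the limit process at $\alpha=d/2$.

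## 2. Distorted plane waves

After dividing the conductances by $c_n$, we may assume that $c_n=1$ and $E=k^2$. Constants $c,C$ do not depend on $n$. We write $X\lesssim Y$ if $X\le n^\varepsilon Y$ for every $\varepsilon>0$ and all large $n$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\varepsilon>0$ the probability of $|X|>n^\varepsilon Y$ decays faster than any power of $n$. All functions of $a$ in Sections 2 and 3 are deterministically bounded by a power of $n$, so $\prec$-bounds imply moment bounds.

### 2.1 Sensitivity and gradient estimates

We use the Efron–Stein inequality and its version for higher moments [BBLM]: for $q\ge2$,
$$\big\langle|F-\langle F\rangle|^q\big\rangle\le C_q\Big\langle\Big(\sum_b\sup_{a'}|F(a')-F(a)|^2\Big)^{q/2}\Big\rangle,\tag{2.1}$$
where $a'$ ranges over the configurations that differ from $a$ only at $b$.

Each linear problem below has the form $(\nabla^*a\nabla+T)f=g$ on a suitable space, where $T$ and the data do not depend on $a$. In each case $\mathcal K=\nabla(\nabla^*a\nabla+T)^{-1}\nabla^*$ satisfies $0\le\mathcal K\le C$. If $a'=a+\delta\mathbf 1_b$, then the new solution $f'$ satisfies
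$$\nabla f'-\nabla f=-\delta\,\nabla f'(b)\,\mathcal K\mathbf 1_b.\tag{2.2}$$
Evaluate this at $b$, exchanging $a$ and $a'$ if $\delta<0$. It follows that
$$\nabla f'(b)=t_b\nabla f(b)\quad\text{for some }t_b\in[c,C]\text{ that does not depend on the data.}\tag{2.3}$$

Marahrens and Otto [MO, Theorem 1] prove that, for i.i.d. uniformly elliptic conductances on $\mathbb Z^d$ with $d\ge2$, the Green function satisfies
$$\langle|\nabla\nabla G(b,b')|^q\rangle^{1/q}\le C_q(1+|b-b'|)^{-d}\qquad\text{for all }q<\infty.\tag{2.4}$$

**Lemma 2.1.** *Fix $\varepsilon>0$. Outside an event whose probability decays faster than any power of $n$, the following holds for all bonds $b$, all $r\in[10,n/4]$ and all functions $f$ on $\mathbb Z^d$:*
$$|\nabla f(b)|\le n^\varepsilon\big(r\max_B|Hf|+r^{-1}[f]_B+[\nabla f]_B\big).$$
*Here $B$ is the cube of radius $r$ around $b$, and $[\,\cdot\,]_B$ is the root mean square over $B$.*

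*Proof.* Extend the conductances within distance $n/3$ of $b$ to an i.i.d. field on $\mathbb Z^d$. Let $g$ be a function with gradient $\nabla\nabla G(\cdot,b)$ for that field, so that $Hg=\nabla^*\mathbf 1_b$ on $B$. By (2.4) and a union bound we may assume that $|\nabla g(b')|\le n^{\varepsilon/2}(1+|b-b'|)^{-d}$ on $B$. Normalise $g$ to vanish at a corner of $B$. Summation along paths gives $|g(x)|\le Cn^{\varepsilon/2}(1+|x-b|)^{1-d}$ on $B$.

Let $\eta$ be supported inside $B$ and equal to one on the concentric cube of half the size, with $|\nabla\eta|\le C/r$. Writing $f^{\rm av}$ for the average of $f$ over the endpoints of a bond, we have
$$\nabla f(b)=\sum_{x\in\mathbb Z^d}g\,H(\eta f)=\sum_{x\in B}\eta\,g\,Hf+\sum_{b'\subset B}a\,\nabla\eta\,(f^{\rm av}\nabla g-g^{\rm av}\nabla f).$$
Inserting the bounds on $g$ and $\nabla g$ gives the claim. ∎

Put $\mathcal J_{jl}(x)=(a\nabla\psi_l)(x,x+\mathbf e_j)$. By the lattice symmetries and $c_n=1$, we have $\langle\mathcal J_{jl}\rangle=\delta_{jl}$.

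**Lemma 2.2.** *We have $\max|\nabla\psi|\prec1$ and $\max|\phi|\prec1$. Moreover, every Fourier coefficient $n^{-d}\sum_xe^{-i\xi\cdot x}(\mathcal J_{jl}(x)-\delta_{jl})$, $\xi\in\frac{2\pi}n\mathbb Z^d$, is $O_\prec(n^{-d/2})$.*

*Proof.* The energy estimate gives $\|\nabla\psi\|\le C$. Apply Lemma 2.1 with $r=n/4$ to $\psi$ minus its mean over $B$, and use the Poincaré inequality. This proves the first bound.

Let $f$ be a deterministic periodic function on bonds. By (2.2) and (2.3), a change of $a_b$ changes $\sum f\nabla\phi$ and $\sum fa\nabla\psi$ by at most
$$C|\nabla\psi(b)|\,\big(|f|+|\mathcal Kf|+|\mathcal K(af)|\big)(b).$$
By (2.1), both sums differ from their means by $O_\prec((\sum|f|^2)^{1/2})$. This gives the bound on the Fourier coefficients.

Finally, $\langle\phi(x)\rangle=0$ by stationarity, and $\phi(x)=\sum f\nabla\phi$, where $f$ is the gradient of the Green function of $\nabla^*\nabla$ on the torus. Since $\sum|f|^2\le C\log n$, the bound on $\phi$ follows. ∎

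### 2.2 A penalised resolvent

Fix a smooth, radial, compactly supported function $\chi\colon\mathbb R^d\to[0,\sqrt2]$ that equals $\sqrt2$ on $\{|p|\le K\}$, where $K\ge2$. Let $\Theta$ be the Fourier multiplier with symbol $k^2\chi(\xi/k)^2$, $\xi\in[-\pi,\pi)^d$. By ellipticity we can choose $K$ so large that $H+\Theta\ge2E$ for all conductances. Then
$$\mathcal A:=H+\Theta-E\ \ge\ c\,(\nabla^*\nabla+k^2),\tag{2.5}$$
both on $\ell^2(\mathbb Z^d)$ and for every phase.

Every $p\in\mathbb R^d$ belongs to $\mathcal L$ for some phase. We can therefore define
$$\Psi_p=E\mathcal A^{-1}e_p,\qquad m(p)=\langle(e_p,\Psi_p)\rangle,\qquad m_0(p)=\frac1{|p|^2+\chi(p)^2-1}.$$
The function $m$ is real and even, and translation invariance gives $\langle\Psi_p\rangle=m(p)e_p$.

**Lemma 2.3.** *Uniformly for $p$ in bounded sets:*

*(i) $\max|\nabla\Psi_p|\prec k$.*

*(ii) $\|\Psi_p-m_0e_p\|\prec k$ and $\|\nabla\Psi_p-ik\,m_0\,e_p\;p\cdot\nabla\psi\|\prec k^2$, where $e_p$ is evaluated at the initial point of the bond.*

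*(iii) $\|m-m_0\|_{C^j}\lesssim k^2$ for every $j$.*

*Proof.* (i) Consider the weight $w(x)=(1+\varepsilon_0k|x-x_0|)^{-l}$ with $l>d$. It satisfies
$$|w(x)/w(y)-1|\le C_l\,\varepsilon_0k|x-y|\,(1+k|x-y|)^l .$$
The kernel of $\Theta$ is bounded by $C_jk^{d+2}(1+k|x|)^{-j}$ for every $j$. By the product rule and Schur's test, the form of $w\mathcal Aw^{-1}-\mathcal A$ on $\ell^2(\mathbb Z^d)$ is bounded by $C_l\varepsilon_0$ relative to $\nabla^*\nabla+k^2$. For small $\varepsilon_0$, (2.5) shows that $\mathcal A$ is invertible on the weighted space, with
$$k\|w\nabla\mathcal A^{-1}f\|_{\ell^2(\mathbb Z^d)}+k^2\|w\mathcal A^{-1}f\|_{\ell^2(\mathbb Z^d)}\le C\|wf\|_{\ell^2(\mathbb Z^d)}.\tag{2.6}$$
Hence $[\Psi_p]_B+k^{-1}[\nabla\Psi_p]_B\le C$ on every cube $B$ of radius $1/k$. The equation for $\Psi_p$ also gives $\max|H\Psi_p|\le Ck^2(1+\max|\Psi_p|)$.

Take $r=n^{-\varepsilon}/k$. Lemma 2.1 and comparison with a local average yield
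$$\max|\nabla\Psi_p|\le Ck\max|\Psi_p|+n^{C\varepsilon}k,\qquad \max|\Psi_p|\le n^{C\varepsilon}+Cr\max|\nabla\Psi_p| .$$
Since $rk\to0$, this proves (i).

(ii) Put $\xi=kp$ and $g=e_p(1+i\xi\cdot\phi)$. By Lemma 2.2, on $b=(x,x+\mathbf e_j)$,
$$\nabla g(b)=e_p(x)\big(i\xi\cdot\nabla\psi(b)+r_b+O_\prec(k^3)\big),\tag{2.7}$$
where $r_b=-\xi_j^2/2-\xi_j\,\xi\cdot\phi(x+\mathbf e_j)$ is real and $O_\prec(k^2)$.

Let $f$ satisfy the same boundary condition as $e_p$, and put $\|f\|_*=\|\nabla f\|+k\|f\|$. The function $h=\bar e_pf$ is periodic, and
$$\overline{e_p(x)}\,\nabla f(b)=\nabla h(b)+i\xi_jh(x)+O\big(k|\nabla f(b)|+k^2|f(x)|\big).$$
Since $(\nabla h,a\nabla\psi)=0$, we obtain, uniformly in $f$,
$$(f,Hg)=\sum_{j,l}\xi_j\xi_l\,(f,e_p\mathcal J_{jl})+O_\prec(k^2\|f\|_*).$$
We have $n^{-d}\operatorname{tr}(\nabla^*\nabla+k^2)^{-1}\le C\log n$. So Lemma 2.2 and the Cauchy–Schwarz inequality in Fourier space give $(f,e_p(\mathcal J_{jl}-\delta_{jl}))\prec\|f\|_*$. Together with $\|g-e_p\|\prec k$, this shows that
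$$(f,\mathcal A(m_0g-\Psi_p))\prec k^2\|f\|_* .$$
Choosing $f=m_0g-\Psi_p$ and using (2.5), we get $\|m_0g-\Psi_p\|_*\prec k^2$. This implies (ii).

(iii) Completing the square and using the last bound gives
$$E\,(e_p,\Psi_p)=2Em_0\operatorname{Re}(e_p,g)-m_0^2\,(g,\mathcal Ag)+O_\prec(k^4).$$
As $\phi$ has spatial mean zero, $(e_p,g)=1$ and $(g,(\Theta-E)g)=E(\chi^2-1)+O_\prec(k^4)$. As $r_b$ is real, (2.7) gives $|\nabla g|^2=(\xi\cdot\nabla\psi)^2+O_\prec(k^4)$. Taking expectations, we find $|m-m_0|\lesssim k^2$.

Next apply (2.6), with $x_0=0$ and $l$ large, to the $p$-derivatives of $e_p$. Average the identity $m(p)=\langle\overline{e_p(x)}\Psi_p(x)\rangle$ over $|x|\le1/k$. This shows that all derivatives of $m$ are bounded uniformly in $n$. Interpolation between $C^0$ and $C^{j'}$, with $j'$ arbitrarily large, proves (iii). ∎

## 3. The effective matrix

### 3.1 Reduction to low frequencies

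Let $\mathcal P=\{p\in\mathcal L\colon\chi(p)\neq0\}$, so that $|\mathcal P|\le C\nu$. Regard $\mathsf B=\Theta^{1/2}\mathcal A^{-1}\Theta^{1/2}$ as a matrix indexed by $\mathcal P$; its entries are $\chi(p)\chi(q)(e_p,\Psi_q)$. Write
$$2\nu(1-\mathsf B)=D+W,\qquad\langle W\rangle=0 .$$
Then $D$ is deterministic and diagonal, with entries
$$D_p=2\nu\,m(p)u(p),\qquad\text{where }u=\frac1m-\chi^2\text{ and }\|u-(|p|^2-1)\|_{C^j}\lesssim k^2\tag{3.1}$$
on bounded sets. For a Hermitian matrix $A$, let $N_A(s)$ be the number of eigenvalues below $s$.

**Lemma 3.1.** *For $|s|\le\log n$, the number of points of $\mathcal N_n$ below $s$ equals $N_{D+W+P(s)}(s)$. Here the Hermitian matrix $P(s)$ is the sum of a matrix with entries $O_\prec(k)$, a diagonal matrix bounded by $C|s||D|/\nu$, and a matrix of norm at most $Cs^2/\nu$.*

*If $\varphi$ is a normalised eigenfunction with $s_j=s$, then the vector $y_p=\chi(p)(e_p,\varphi)$ satisfies $(D+W+P(s)-s)y=0$, and*
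$$\Big\|\varphi-\sum_p\chi(p)m(p)\,y_p\,e_p\Big\|\prec k\sum_p|y_p|+\nu^{-1}.\tag{3.2}$$

*Proof.* Put $\mathcal A_s=\mathcal A-sE/\nu>0$. By the Birman–Schwinger principle, $H-E(1+s/\nu)=\mathcal A_s-\Theta$ has as many negative eigenvalues as
$$2\nu(1-\Theta^{1/2}\mathcal A_s^{-1}\Theta^{1/2})=D+W-2sE\,\Theta^{1/2}\mathcal A^{-2}\Theta^{1/2}+O(s^2/\nu).$$
We define $P(s)$ by writing this matrix as $D+W+P(s)-s$. The entries of $2E\,\Theta^{1/2}\mathcal A^{-2}\Theta^{1/2}$ are $2\chi(p)\chi(q)(\Psi_p,\Psi_q)$, which equals $2\chi^2m^2\delta_{pq}+O_\prec(k)$ by Lemma 2.3. For $|p|\le K$ we have $2\chi^2m^2=(1+u/2)^{-2}$, and otherwise $u\ge1$. Hence $|1-2\chi^2m^2|\le C|D_p|/\nu$, which proves the first claim.

The second claim follows from $\varphi=\mathcal A_s^{-1}\Theta\varphi=\sum_p\chi(p)y_p\Psi_p+O(|s|/\nu)$ and Lemma 2.3. ∎

**Lemma 3.2.** *For every deterministic real diagonal matrix $B$,*
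$$\langle|W_{pq}|^2\rangle\lesssim\sigma^2,\qquad\langle WBW\rangle\text{ is diagonal},\qquad\operatorname{Var}\,(WBW)_{pq}\lesssim\sigma^4\operatorname{tr}B^2 .\tag{3.3}$$

*Proof.* Define vectors $v_b$ by $v_b(p)=k^{-1}\chi(p)\overline{\nabla\Psi_p(b)}$. Lemma 2.3(i) and (2.5) give
$$v_b(p)\prec1,\qquad\sum_b|v_b^*y|^2\le Cn^d|y|^2\quad\text{for all }y\in\mathbb C^{\mathcal P}.$$
If $a'=a+\delta\mathbf 1_b$, the resolvent identity shows that
$$W(a')-W(a)=2\nu n^{-d}\,\delta\;v_b(a)\,v_b(a')^*.\tag{3.4}$$
Here $v_b(a')=t_bv_b(a)$ by (2.3), and $\nu n^{-d}\asymp\sigma n^{-d/2}$. Thus (2.1) gives $W_{pq}\prec\sigma$.

A translation of $a$ by $x$ multiplies $(WBW)_{pq}$ by $e^{ik(q-p)\cdot x}$. Its mean therefore vanishes for $p\ne q$.

By (3.4), the sum over $b$ of the squared changes of $(WBW)_{pq}$ is
$$\prec\ \sigma^2\big(|BW_{\cdot p}|^2+|BW_{\cdot q}|^2\big)+\sigma^4n^{-d}(\operatorname{tr}|B|)^2\ \prec\ \sigma^4\operatorname{tr}B^2,$$
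where $W_{\cdot p}$ is the $p$-th column. Another application of (2.1) finishes the proof. ∎

### 3.2 Gaussian approximation

Put $\hat p=\chi(p)m_0(p)\,p$.

**Proposition 3.3.** *Let $\alpha$ be as in Theorem 1.3. There are i.i.d. centred Gaussian real symmetric $d\times d$ matrices $\Xi_x$, indexed by the sites of the torus, such that*
$$\mathcal W_{pq}=2\nu n^{-d}\sum_xe^{ik(q-p)\cdot x}\;\hat p\cdot\Xi_x\hat q\qquad\text{and}\qquad Q(p,q)=4\nu^2n^{-d}\operatorname{Var}(\hat p\cdot\Xi_0\hat q)$$
*have the following properties.*

*(i) $Q(p,q)\ge c\sigma^2(\hat p\cdot\hat q)^2$, and $\|Q\|_{C^j}\lesssim\sigma^2$ for every $j$.*

*(ii) $\big|\langle|W_{pq}|^2\rangle-Q(p,q)\big|\lesssim\sigma^2n^{-1/8}$ for all $p,q\in\mathcal P$.*

*(iii) If $S\subset\mathcal P$ is deterministic and $|S|\le n^{1/50}$, then $a$ and $\Xi$ can be coupled so that the submatrices satisfy $\|W_S-\mathcal W_S\|\to0$ in probability.*

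*Proof.* Let $L=\lfloor n^{1/4}\rfloor$ and note that $kL\le n^{-1/8}$. Consider the cubes $\square=x_\square+\{0,\dots,L\}^d\subset[0,n]^d$ with $x_\square\in L\mathbb Z^d$. To each cube assign the bonds that have an endpoint in its interior. Let $\psi^\square$ be the solution of $H\psi^\square=0$ in the interior with boundary values $\psi^\square(x)=x$. The matrices
$$A_\square=\sum_{b\in\square}a_b\,\nabla\psi^\square(b)\otimes\nabla\psi^\square(b)$$
are i.i.d. If $a'=a+\delta\mathbf 1_b$ with $b\in\square$, then harmonicity gives
$$A_\square(a')-A_\square(a)=\delta\;\nabla\psi^\square(b;a)\otimes\nabla\psi^\square(b;a').\tag{3.5}$$

The difference $\psi-\psi^\square$ is harmonic with boundary values $\phi$. By the maximum principle it is $O_\prec(1)$, so $\max|\nabla\psi^\square|\prec1$. Comparison with the function that equals $\phi$ on the boundary and vanishes inside gives
$$\sum_{b\in\square}|\nabla\psi-\nabla\psi^\square|^2\prec L^{d-1}.\tag{3.6}$$
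By (2.1), (2.3) and (3.5), $A_\square-\langle A_\square\rangle\prec L^{d/2}$. We let $\Xi_x$ have the covariance of $L^{-d/2}A_\square$. The upper bounds in (i) follow.

For the lower bound, let $a'$ arise by resampling $a_b$. By (3.5) and (2.3), for $p\in\mathbb R^d$,
$$\operatorname{Cov}(p\cdot A_\square p,a_b)=\tfrac12\big\langle(a'_b-a_b)\;p\cdot(A_\square(a')-A_\square(a))p\big\rangle\ge c\operatorname{Var}(a_b)\,\big\langle(p\cdot\nabla\psi^\square(b))^2\big\rangle .$$
The boundary values force $\sum_{b\in\square}(p\cdot\nabla\psi^\square)^2\ge cL^d|p|^2$. By the symmetries of the cube, $\operatorname{Cov}(A_\square,\sum_{b\in\square}a_b)$ is a multiple of the identity, and we have just seen that the multiple is at least $cL^d$. The Cauchy–Schwarz inequality now gives $\operatorname{Var}(p\cdot A_\square q)\ge cL^d(p\cdot q)^2$. This completes (i).

Next, define
$$\widetilde W_{pq}=2\nu n^{-d}\sum_\square e^{ik(q-p)\cdot x_\square}\;\hat p\cdot(A_\square-\langle A_\square\rangle)\hat q .$$
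By (3.5), $\widetilde W$ satisfies (3.4) with $v_b$ replaced by $\tilde v_b(p)=-i\,\overline{e_p(x_\square)}\,\hat p\cdot\nabla\psi^\square(b)$ for $b\in\square$, and by $\tilde v_b=0$ on unassigned bonds. Lemma 2.3(ii) and (3.6) show that
$$n^{-d}\sum_b|v_b(p)-\tilde v_b(p)|^2\prec k^2L^2+L^{-1}+L/n\le Cn^{-1/4}.$$
Both $v_b(p)$ and $\tilde v_b(p)$ are $O_\prec(1)$, and resampling preserves the law of $a$. The Efron–Stein inequality therefore gives
$$\langle|W_{pq}-\widetilde W_{pq}|^2\rangle\lesssim\sigma^2n^{-1/4}.\tag{3.7}$$

Let $\widetilde{\mathcal W}$ arise from $\widetilde W$ by replacing $A_\square-\langle A_\square\rangle$ with the sum of the $\Xi_x$ over $x\in x_\square+[0,L)^d$. It is Gaussian and has the covariance of $\widetilde W$. Comparing phases,
$$\langle|\widetilde{\mathcal W}_{pq}-\mathcal W_{pq}|^2\rangle\lesssim\sigma^2(k^2L^2+L/n)\lesssim\sigma^2n^{-1/4}.\tag{3.8}$$
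Since $\langle|\mathcal W_{pq}|^2\rangle=Q(p,q)$, assertion (ii) follows from (3.7) and (3.8).

For (iii) we use Yurinskii's coupling [P, Chapter 10]. It states that a sum of independent centred vectors $X_i\in\mathbb R^N$ can be coupled with a Gaussian vector of the same covariance so that their distance exceeds $3\delta$ with probability at most $C\gamma(1+|\log\gamma|)$, where $\gamma=N\delta^{-3}\sum_i\langle|X_i|^3\rangle$. Apply this to $\widetilde W_S/\sigma$ with $\delta=n^{-1/8}$. Then
$$\gamma\lesssim|S|^5\,n^{3/8}(L/n)^{d/2}\le n^{1/10-3/8}.$$
Together with (3.7) and (3.8), this gives $\|W_S-\mathcal W_S\|\le\sigma|S|n^{-1/9}$ with probability tending to one. The right-hand side tends to zero. ∎

## 4. Lattice points in thin shells

Put $\mu_p=\nu(|p|^2-1)$ if $d=2$, and $\mu_p=\nu u(p)$ if $d\ge3$. Let $\zeta(p)=\nu u(p)-\mu_p$. In $d=2$ we have $\nu k^2\asymp\sigma^2$. So (3.1) gives, in all dimensions,
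$$D_p=2m(p)\,(\mu_p+\zeta(p)),\qquad\|\zeta\|_{C^j}\lesssim\sigma^2 .\tag{4.1}$$
In the situation of Theorem 1.3, define
$$M=\sigma^{30},\qquad S=\{p\in\mathcal P\colon|D_p|\le M\}.$$
Since $2m=(1+u/2)^{-1}$ near the unit sphere and $M^2/\nu\to0$, we have
$$D_p=\mu_p+\zeta(p)+o(1)\ \text{ on }S,\qquad\{|\mu_p|\le M/2\}\subset S\subset\{|\mu_p|\le2M\}.\tag{4.2}$$
Let $\mathbb A=\{1/2\le|p|\le2\}$, and let $\varsigma$ be the uniform probability measure on the unit sphere. For a function $F$ on $\mathbb A\times\mathbb R$, put
$$\Delta_r(F)=\sum_{p\in\mathcal L\cap\mathbb A}F(p,\mu_p/r)-r\iint F(p,t)\,\varsigma(dp)\,dt .$$

**Proposition 4.1.** *In the situation of either theorem, for most parameters:*

*(i) $\#\{p\in\mathcal P\colon|D_p|\le r\}\lesssim r$ for all $r\ge\max(1,\sigma^2)$.*

*In the situation of Theorem 1.3, there is an integer $J=J(d)$ such that, for most parameters, the following also hold.*

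*(ii) $|\Delta_r(F)|\le r\sigma^{-1/2}\|F\|_{C^J}$ for all $r=2^j\sigma^2\le8M$, $j\ge0$, and all smooth $F$ that vanish for $|t|\ge1$.*

*(iii) If $p_1,\dots,p_4\in S$ and $p_1-p_2=p_3-p_4$, then $p_1=p_2$ or $p_1=p_3$, or else $\beta=1$ and $p_1=-p_4$.*

*Proof of (i).* The average of $\#\{p\in\mathcal P\colon|\mu_p|\le r\}$ over the parameter is at most $Cr$. By Markov's inequality and a union bound over dyadic $r$, for most parameters this number is at most $r\log^2n$ for all $r\ge1$. Now use (4.1). ∎

*Proof of (ii).* It suffices to show, for some $J_0$ and each smooth $F$ that vanishes for $|t|\ge2$, that
$$\text{the mean square of }\Delta_r(F)\text{ over the parameter is }\lesssim r\|F\|^2_{C^{J_0}}.\tag{4.3}$$
Indeed, cut $F$ off near the sphere, expand it in a Fourier series in $(p,t)$, and apply (4.3) to each mode times a fixed cutoff. With $J=J_0+d+2$, the supremum of $|\Delta_r(F)|$ over $\|F\|_{C^J}\le1$ then has average $\lesssim\sqrt r\le r/\sigma$. Markov's inequality gives (ii). To prove (4.3), assume $\|F\|_{C^{J_0}}\le1$.

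*Case $d\ge3$.* The Fourier coefficients of $\theta\mapsto\sum_pF(p,\mu_p/r)$ are
$$\rho^d\int F(p,\nu u(p)/r)\,e^{-2\pi i\rho\,x\cdot p}\,dp,\qquad x\in\mathbb Z^d.$$
By (3.1), the coefficient with $x=0$ is $r\iint F+O(1)$, and the relevant level surfaces of $u$ are smooth and uniformly convex. For $x\ne0$, stationary phase on these surfaces gives the bound $Cr(\rho|x|)^{-(d-1)/2}$. If we first integrate by parts once, we obtain the same bound multiplied by $\nu/(r\rho|x|)$. By Parseval's identity, the variance is at most
$$Cr^2\sum_{x\neq0}(\rho|x|)^{1-d}\min\Big(1,\frac{\rho^{d-1}}{r|x|}\Big)^2\le Cr .$$

*Case $d=2$.* Here $\mu_p=\pi(|z|^2-\rho^2)$ with $z=\rho p\in\mathbb Z^2+\theta$. At most $C\rho$ points contribute to the sum, so replacing $F(p,t)$ by $F(p/|p|,t)$ changes it by $O(1)$. After this replacement, Poisson summation gives $\Delta_r(F)=\sum_{x\ne0}e^{2\pi i\theta\cdot x}I_x(\rho)$, where
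$$I_x(\rho)=r\iint F(p,t)\,e^{-2\pi i\rho_t\,x\cdot p}\,\varsigma(dp)\,dt,\qquad\rho_t=(\rho^2+rt/\pi)^{1/2}.$$
Stationary phase in $p$ and integration by parts in $t$ show that
$$I_x(\rho)=r(\rho|x|)^{-1/2}\sum_\pm e^{\pm2\pi i\rho|x|}\,h_x^\pm(\rho),\qquad|(\rho\partial_\rho)^lh_x^\pm|\le C(1+r|x|/\rho)^{-2}\quad(l\le4).$$
Treat the two signs separately. Average the square over $\rho$ against a smooth weight, and integrate by parts four times. Using symmetry in $x$ and $x'$, we bound the mean square by
$$\frac{Cr^2}\rho\sum_{x\ne0}\frac1{|x|\,(1+r|x|/\rho)^4}\sum_{x'\neq0}\big(1+\rho\,\big||x|-|x'|\big|\big)^{-4}.$$
An integer $j$ has $O_\varepsilon(j^\varepsilon)$ representations as a sum of two squares. The inner sum is therefore at most $C_\varepsilon|x|^\varepsilon(1+|x|/\rho)$, and the whole expression is $\lesssim r$. ∎

*Proof of (iii).* Put $v=p_1-p_2$, $w=p_1-p_3$ and $g=p_1+p_4$. The four points are $(g\pm v\pm w)/2$. Comparing their squared lengths bounds the three inner products between $v$, $w$ and $g$.

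*Case $d=2$.* If the conclusion fails, the vectors $\rho v,\rho w\in\mathbb Z^2$ and $\rho g\in\mathbb Z^2+2\theta$ are all non-zero. Hence their lengths are bounded below by a constant depending on $\theta$. Their pairwise inner products are $O(M)$, and the longest of them has length at least $\rho/2$.

The other two have components $O(M/\rho)$ in the direction of the longest. They are thus almost parallel to each other, so the product of their lengths is $O(M)$. One of them is an integer vector $y$. Consequently, $z=\rho p_1$ satisfies $|y\cdot z|\le CM^2$ for some $y\in\mathbb Z^2$ with $0<|y|\le CM$.

There are at most $CM^4\rho$ such points $z$ with $|z|\le C\rho$. Each lies in $\rho S$ for a set of values of $\rho^2$ of measure $O(M)$. Since $M^5\rho=o(\rho^2)$, the exceptional energies have vanishing relative measure.

*Case $d\ge3$.* Put $h=2M/\nu$, $U=\{p\in\mathbb A\colon|u(p)|\le h\}\supset S$ and $\varepsilon=M^{-3}$. On $U$ we have $|p|^2=1+O(n^{-1/2})$, so the three inner products are $O(n^{-1/2})$. The $\theta$-average of the number of points of $\mathcal L$ in a set is $\rho^d$ times its volume.

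We first note that
$$|U\cap(U-v')|\le Ch^2/|v'|\qquad\text{for }v'\ne0.\tag{4.4}$$
Indeed, on each level surface of $u$ in $U$, the function $(u(p+v')-u(p))/|v'|$ is $C^3$-close to $2p\cdot v'/|v'|+|v'|$. Its only critical points are a non-degenerate maximum and a non-degenerate minimum. As the surface has dimension at least two, the preimage of an interval has area at most $C$ times its length. The coarea formula gives (4.4).

Suppose that $v,w\neq0$ and that one of $v,w,g$ is shorter than $\varepsilon$. Then two points of $S$ differ by some $v'\in\rho^{-1}\mathbb Z^d$ with $0<|v'|<\varepsilon$ or $\big||v'|-2\big|<2\varepsilon$. By (4.4), the average number of such pairs is at most $C\rho^{2d}h^2\varepsilon\le C/M$.

Otherwise, $v,w,g$ are almost orthogonal and have length at least $\varepsilon$. For fixed $v,w$, the differential of
$$p\mapsto\big(u(p),u(p-v),u(p-w)\big)$$
at $p_1$ then has smallest singular value at least $c\varepsilon$. Cover the possible $p_1$ by $C\varepsilon^{-d}$ balls of radius $c\varepsilon$, and apply the implicit function theorem in each ball. The possible $p_1$ have total volume at most $Ch^3\varepsilon^{-6}$.

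The constraint $v\cdot w=O(n^{-1/2})$ leaves at most $C\rho^{2d}n^{-1/2}/\varepsilon$ pairs $(v,w)$. The average number of such quadruples is therefore at most
$$C\rho^{3d}h^3\varepsilon^{-7}n^{-1/2}\le CM^{24}n^{-1/2}.$$
This tends to zero because $\alpha-d/2<1/2000$. ∎

We will use (ii) in the following form. Let $\Phi\ge0$ be a function on $\mathbb A\times\mathbb R$ with $|\partial_p^i\partial_t^j\Phi|\le\Lambda(|t|+\sigma^2)^{-1-j}$ for $|i|+j\le J$. A dyadic partition of unity in $t$ and (4.2) give
$$\iint_{|t|\le M/8}\Phi\,d\varsigma\,dt-\frac{C\Lambda\log n}{\sqrt\sigma}\ \le\ \sum_{p\in S}\Phi(p,\mu_p)\ \le\ \iint_{|t|\le8M}\Phi\,d\varsigma\,dt+\frac{C\Lambda\log n}{\sqrt\sigma}.\tag{4.5}$$
From now on, the parameters are chosen as in Proposition 4.1.

## 5. Auxiliary spectral statements and proof of Theorem 1.2

### 5.1 Relatively small perturbations

**Lemma 5.1.** *Let $A,P$ be Hermitian with $\pm P\le\delta(|A|+1)$, where $\delta\le1/2$. Let $s\in\mathbb R$ and $s'=2\delta(|s|+1)$. Then*
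$$N_A(s-s')\le N_{A+P}(s)\le N_A(s+s').$$
*If $(A+P-s)y=0$, then*
$$\big|(|A|+1)^{1/2}y\big|\le2(|s|+1)|y|,\qquad\big|(|A|+1)^{-1/2}(A-s)y\big|\le s'|y| .$$

*Proof.* The first claim is the min-max principle, applied to $A\pm\delta(|A|+1)$. For the second, put $w=|A|+1$. Then $|w^{-1/2}(A-s)y|=|w^{-1/2}Py|\le\delta|w^{1/2}y|$. The spectral theorem gives $|w^{1/2}y|\le|w^{-1/2}(A-s)y|+(|s|+1)|y|$. Combine the two inequalities. ∎

Given a real diagonal matrix $D$ and $r>0$, we write
$$w_r=|D|+r,\qquad\|X\|_r=\|w_r^{-1/2}Xw_r^{-1/2}\|.$$
Comparison with the Hilbert–Schmidt norm shows that $\|X\|_r\le\operatorname{tr}w_r^{-1}\cdot\max|X_{pq}|$. For the matrix $D$ of Section 3 and $r\ge\max(1,\sigma^2)$, Proposition 4.1(i) gives $\operatorname{tr}w_r^{-1}\lesssim1$. By Lemma 3.1, for such $r$,
$$\sup_{|s|\le\log n}\|P(s)\|_r\prec k+\nu^{-1}.\tag{5.1}$$

*Proof of Theorem 1.2.* By (5.1) and $W_{pq}\prec\sigma$, we have $\|W+P(s)\|_1\prec\sigma+k+\nu^{-1}$, which is bounded by a negative power of $n$. Lemmas 3.1 and 5.1, with $A=D$, prove (i).

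They also show that the vector $y$ associated with an eigenfunction satisfies $\sum_p(|D_p|+1)|y_p|^2\le C$ and $\sum_{|D_p-s_j|>\varepsilon}|y_p|^2\to0$. The first bound gives $\sum|y_p|\lesssim1$ by the Cauchy–Schwarz inequality. Now (3.2) proves (ii).

In $d=2$, (4.1) shows that $D_p-\mu_p\to0$ whenever one of the two numbers stays bounded, and that they have the same sign otherwise. So $D_p$ may be replaced by $\mu_p$. ∎

### 5.2 Removing the distant levels

The next lemma says that distant levels act only through a deterministic diagonal shift. We will use it twice, with different matrices.

**Lemma 5.2.** *Let $\tau$ be a fixed positive power of $n$. Let $D$ be a deterministic real diagonal matrix, of dimension and norm at most $n^C$, with $\#\{|D_p|\le r\}\lesssim r$ for $r\ge\tau^2$. Let $W$ be a random Hermitian matrix that satisfies (3.3) with $\tau$ in place of $\sigma$. Put $S=\{|D_p|\le\tau^{30}\}$, let $T$ be its complement, and define*
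$$A=D_S+W_S-\operatorname{diag}\Big(\sum_{q\in T}\frac{\langle|W_{pq}|^2\rangle}{D_q}\Big)_{p\in S}.$$
*With probability tending to one, the following holds. For every $|s|\le\log n$ and every Hermitian $P$ with $\|P\|_{\tau^5}\le\tau^{-7}$, there is a Hermitian $P'$ with $\pm P'\le\tau^{-1/2}(|A|+1)$ such that:*

*(i) $N_{D+W+P}(s)=N_{A+P'}(s)+N_{D_T}(0)$.*

*(ii) If $(D+W+P-s)y=0$, then $(A+P'-s)y_S=0$ and $\sum_p(|D_p|+\tau^5)|y_p|^2\lesssim\tau^5|y|^2$.*

*Proof.* Put $\Gamma=\tau^5$ and $R=\tau^{30}$. For $r\ge\tau^2$ we have $\operatorname{tr}w_r^{-1}\lesssim1$ and $\operatorname{tr}w_r^{-2}\lesssim1/r$. Let $B$ be diagonal with $|B|\le2w_r^{-1}$, and let $r'\ge\tau^2$. Bounding the operator norm by the Hilbert–Schmidt norm, we get from (3.3)
$$\|\langle WBW\rangle\|\lesssim\tau^2,\qquad\big\langle\|WBW-\langle WBW\rangle\|_{r'}^2\big\rangle\lesssim\tau^4/r.\tag{5.2}$$
Note that $\|W\|_r^2=\|Ww_r^{-1}W\|_r$. By (5.2) and Markov's inequality, with probability tending to one,
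$$\|W\|_\Gamma\lesssim\tau^{-1/4},\qquad\|W\|_R\lesssim\tau^{-13/2},\qquad\|WB_0W-\langle WB_0W\rangle\|_\Gamma\lesssim\tau^{-13},$$
where $B_0=D^{-1}\mathbf 1_T$. We work on this event.

On $T$ we have $|D|\ge w_R/2$, while $\|W+P-s\|_R\lesssim\tau^{-13/2}$. The block $(D+W+P-s)_T$ is therefore invertible and has as many negative eigenvalues as $D_T$. A Neumann series gives
$$\big\|w_R^{1/2}\big[(D+W+P-s)_T^{-1}-D_T^{-1}\big]w_R^{1/2}\big\|\lesssim\tau^{-13/2}.$$
Also $\|w_\Gamma^{-1/2}Xw_R^{-1/2}\|\le\|X\|_\Gamma$ for every matrix $X$. It follows that the Schur complement of this block is $A+P'-s$, with $\|P'\|_\Gamma\le\tau^{-6}$. Additivity of the inertia gives (i), and the first part of (ii) is immediate.

It remains to compare $w_\Gamma$ with $|A|+1$ on $S$. We have $\|A-D_S\|_\Gamma\le1/4$. For $\eta\ge\Gamma$, a Neumann series gives $\|w_\Gamma^{1/2}(A-i\eta)^{-1}w_\Gamma^{1/2}\|\le4$. Taking imaginary parts,
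$$\eta\,(A^2+\eta^2)^{-1}\le4w_\Gamma^{-1}.$$
Sum over dyadic $\eta$ from $\Gamma$ up to a power of $n$ that exceeds $\|A\|$, and invert the resulting operator inequality. This yields
$$w_\Gamma\le C\log n\,(|A|+\Gamma)\le C\,\Gamma\log n\,(|A|+1).\tag{5.3}$$
The bound on $P'$ follows. By (5.3) and Lemma 5.1, $|w_\Gamma^{1/2}y_S|^2\lesssim\Gamma|y|^2$. Solving for $y_T$ gives $|w_R^{1/2}y_T|\le C|w_\Gamma^{1/2}y_S|$, which completes (ii). ∎

## 6. Proof of Theorem 1.3

### 6.1 A matrix with independent entries

Apply Lemma 5.2 with $\tau=\sigma$ to the matrices $D$, $W$ and $P(s)$ of Section 3. Its hypotheses hold by Lemma 3.2, Proposition 4.1(i) and (5.1). Define
$$Z(p)=\sum_{q\in\mathcal P\setminus S}\frac{Q(p,q)}{D_q},\qquad\mathcal H=\operatorname{diag}\big(\mu_p+\zeta(p)-Z(p)\big)_{p\in S}+\mathcal W_S .$$
Then $\|Z\|_{C^j}\lesssim\sigma^2$ for every $j$. Since $|S|\lesssim\sigma^{30}$, Proposition 3.3 applies. Together with (4.2), it shows that the matrix $A$ of Lemma 5.2 satisfies $\|A-\mathcal H\|\to0$ in probability. By Lemmas 3.1, 5.1 and 5.2,
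$$\mathcal N_n\text{ is locally close to the spectrum of }\mathcal H.\tag{6.1}$$

The Fourier coefficients of $\Xi$ at distinct pairs of frequencies $\pm k(q-p)$ are independent. They are circular complex Gaussian for $p\ne q$, since these frequencies are small and non-zero. If $\beta=2$, Proposition 4.1(iii) therefore shows that the entries of $\mathcal H$ above the diagonal are independent of each other and of the diagonal. Their variances are $Q(p,q)$.

If $\beta=1$, then $S=-S$, and $\mu,\zeta,Z$ are even. For $q\ne\pm p$, the block of $\mathcal H$ with rows $p,-p$ and columns $q,-q$ is
$$\begin{pmatrix}\mathcal W_{pq}&\mathcal W_{p,-q}\\ \overline{\mathcal W_{p,-q}}&\overline{\mathcal W_{pq}}\end{pmatrix}.$$
By Proposition 4.1(iii), the blocks above the diagonal are independent of each other and of the diagonal blocks. Moreover, $\mathcal W_{pq}$ and $\mathcal W_{p,-q}$ are independent, with common variance $Q(p,q)$. In real orthonormal bases of the planes spanned by $e_{\pm p}$, each such block thus has four i.i.d. real Gaussian entries of variance $Q(p,q)$. We choose these bases so as to diagonalise the diagonal blocks, and label the basis vectors again by $\pm p$.

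In both cases, we condition on the diagonal entries or blocks of $\mathcal W_S$. With probability tending to one, $\mathcal H$ is then *admissible* in the following sense.

- Its diagonal entries are deterministic and equal $\mu_p+\zeta(p)-Z(p)+O(\sigma^{3/2})$.
- Its entries above the diagonal are independent centred Gaussians, real if $\beta=1$ and circular if $\beta=2$.
- Their variances satisfy $s_{pq}\lesssim\sigma^2$, and $s_{pq}=Q(p,q)+O(\sigma)$ for $q\ne\pm p$.

### 6.2 A local law

Fix $\kappa\in(0,1/(30J)]$ and put $\tau=\sigma^\kappa$.

**Lemma 6.1.** *Let $G(z)$ be the resolvent of an admissible matrix. With probability tending to one, uniformly in $|x|\le\sigma^2$ and $\tau\le\eta\le n$,*
$$\sum_p|G_{pp}(x+i\eta)|\le2\log^2n,\qquad|G_{pp}(x+i\eta)|\lesssim\frac1{|\mu_p|+\sigma^2}.\tag{6.2}$$
*If in addition $\eta\le\sigma^3$, then*
$$\operatorname{Im}\operatorname{tr}G(x+i\eta)=\pi+o(1).\tag{6.3}$$

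*Proof.* We have $|G_{pp}'|\le\operatorname{Im}G_{pp}/\eta$. It therefore suffices to consider integers $x$ and $\eta$. The same inequality shows that halving $\eta$ changes $|G_{pp}|$ and $\operatorname{Im}G_{pp}$ by at most a factor two. We prove the following by induction from $2\eta$ to $\eta$:

(a) $\sum_q|G_{qq}|\le\log^2n$;

(b) if $\eta\le2\sigma^2$, then $\sum_q(p\cdot q)^2\operatorname{Im}G_{qq}\ge|p|^2/d$ for all $p\in\mathbb R^d$.

Both are trivial for $\eta\ge n$. Assume them at $2\eta$, and define, at $x+i\eta$,
$$z(p)=x+i\eta+Z(p)-\zeta(p)+\sum_{q\in S}Q(p,q)\,G_{qq},\qquad p\in\mathbb A.$$
By the induction hypothesis and Proposition 3.3(i),
$$\operatorname{Im}z\ge c\sigma^2,\qquad\|z-i\eta\|_{C^J}\lesssim\sigma^2.\tag{6.4}$$
For the first inequality, use (b) if $\eta\le\sigma^2$, and $\operatorname{Im}z\ge\eta$ otherwise.

Let $G^{(p)}$ be the resolvent of the matrix with row and column $p$ removed. The resolvent identities give
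$$\sum_{q\neq p}|G_{qq}-G^{(p)}_{qq}|=\sum_{q\neq p}\frac{|G_{qp}G_{pq}|}{|G_{pp}|}\le\frac1\eta,\qquad\sum_{q,q'}|G^{(p)}_{qq'}|^2=\frac{\operatorname{Im}\operatorname{tr}G^{(p)}}\eta\lesssim\frac1\eta .$$
Schur's formula expresses $1/G_{pp}$ through the quadratic form of $G^{(p)}$ in the $p$-th column, which is independent of $G^{(p)}$. Conditionally on $G^{(p)}$, this Gaussian form has mean $\sum_qs_{pq}G_{qq}^{(p)}$. Its fluctuation is $O_\prec(\sigma^2)$ times the Hilbert–Schmidt norm of $G^{(p)}$. By a union bound we may use this estimate for all $p,x,\eta$ simultaneously. We obtain
$$\big|G_{pp}^{-1}-(\mu_p-z(p))\big|\lesssim\sigma^2\tau^{-1/2}.$$
By (6.4) this error is $o(\operatorname{Im}z(p))$. Hence both $|G_{pp}|$ and $\operatorname{Im}G_{pp}$ agree with the corresponding quantities for $(\mu_p-z(p))^{-1}$, up to a factor $1+o(1)$. This gives the second bound in (6.2).

By (6.4), the functions $|t-z(p)|^{-1}$ and $\operatorname{Im}(t-z(p))^{-1}$ satisfy the hypothesis of (4.5) with $\Lambda\lesssim1$. The first of them gives $\sum_q|G_{qq}|\le C\log n$, which proves (a). If $\eta\le\sigma^3$, the second has $t$-integral $\pi+o(1)$ over both ranges in (4.5), whatever the value of $z(p)$. Thus, for every fixed smooth $f\ge0$,
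$$\sum_qf(q)\operatorname{Im}G_{qq}=\pi\int f\,d\varsigma+o(1).$$
Taking $f=1$ proves (6.3). Taking $f$ quadratic proves (b), since $\int(p\cdot q)^2\varsigma(dq)=|p|^2/d$. ∎

### 6.3 Proof of Theorem 1.3(i)

Let $X$ denote a GOE matrix if $\beta=1$ and a GUE matrix if $\beta=2$, with off-diagonal variance one. We use the following result.

**Theorem 6.2 ([LSY, Theorem 2.2]).** *Let $V$ be a deterministic real diagonal $N\times N$ matrix with $\|V\|\le N^C$. Suppose that, for some $\varepsilon>0$,*
$$g\ge N^{-1+\varepsilon},\qquad\ell\le N^{-\varepsilon},\qquad N^\varepsilon g\le t\le N^{-\varepsilon}\ell^2,$$
*and that $c\le N^{-1}\operatorname{Im}\operatorname{tr}(V-x-i\eta)^{-1}\le C$ for $|x|\le\ell$ and $g\le\eta\le10$. Let $\varrho_t$ be the density of the free convolution of the spectral distribution of $V$ with the semicircle law of variance $t$. Then, for $|x|\le\ell/2$, the correlation functions of the eigenvalues of $V+\sqrt{t/N}\,X$, centred at $x$ and multiplied by $N\varrho_t(x)$, converge to those of $\mathrm{Sine}_\beta$ when tested against smooth compactly supported functions.*

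This implies convergence in law, since $\mathrm{Sine}_\beta$ is determined by its correlation functions.

*Step 1: completing the Gaussian component.* With probability tending to one, $\|\mathcal H\|\le n$. Then the spectral theorem gives
$$Y:=(|\mathcal H|+1)^{-1}\le C\tau\sum_{j\ge0\colon2^j\tau\le n}\operatorname{Im}G(i2^j\tau).$$
By (6.2),
$$Y_{pp}\lesssim\frac\tau{|\mu_p|+\sigma^2}.\tag{6.5}$$

Let $\mathcal M$ consist of the pairs $(p,q)$ with $q=\pm p$ or $Q(p,q)<\tau^2$. In the latter case $|p\cdot q|\le C\tau/\sigma$, by Proposition 3.3(i). Put $\varepsilon_1=\sigma^{-1/(4J)}$. For fixed $p$, apply (4.5) to
$$\Phi(q,t)=f(p\cdot q/\varepsilon_1)\,(t^2+\sigma^4)^{-1/2},$$
where $f$ is a fixed bump function. Here $\Lambda\le C\sigma^{1/4}$, and we obtain
$$\sum_{q\colon(p,q)\in\mathcal M}(|\mu_q|+\sigma^2)^{-1}\lesssim\varepsilon_1 .$$

Take $X$ independent of $\mathcal H$, and let $X_{\mathcal M}$ retain only its entries in $\mathcal M$. Since $|Y_{pq}|^2\le Y_{pp}Y_{qq}$, the conditional mean of the squared Hilbert–Schmidt norm of $\tau Y^{1/2}X_{\mathcal M}Y^{1/2}$ is at most
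$$C\tau^2\sum_{(p,q)\in\mathcal M}Y_{pp}Y_{qq}\lesssim\tau^4\varepsilon_1 .$$
This is a negative power of $n$. By Lemma 5.1, the spectra of $\mathcal H$ and $\mathcal H+\tau X_{\mathcal M}$ are locally close.

The latter matrix has the law of $\mathcal H'+\tau X$. Here $\mathcal H'$ is independent of $X$, and arises from $\mathcal H$ by lowering the variances outside $\mathcal M$ by $\tau^2$. In particular, $\mathcal H'$ is admissible.

*Step 2: restriction to a short window.* Condition on a value of $\mathcal H'$ that has norm at most $n$ and satisfies the conclusions of Lemma 6.1. By the invariance of $X$, we may assume that $\mathcal H'$ is diagonal, with entries $h_j$. By (6.2), $\#\{|h_j|\le r\}\lesssim r$ for $r\ge\tau$.

Centre the counting measure of the $h_j$ at any point of $[-\sigma,\sigma]$, and rescale both space and mass by $\tau^{3/2}$. By (6.3), its Poisson integral converges to one throughout the upper half-plane. So it converges vaguely to Lebesgue measure, and
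$$\#\{j\colon h_j\in I\}=(1+o(1))|I|\quad\text{uniformly over intervals }I\subset[-\sigma,\sigma]\text{ with }|I|\ge\tau^{3/2}.\tag{6.6}$$

A direct Gaussian computation shows that $\tau X$ satisfies (3.3) with $\tau$ in place of $\sigma$. We apply Lemma 5.2 a second time, now with $D=\mathcal H'$, $W=\tau X$ and $P=0$. It shows that the spectrum of $\mathcal H'+\tau X$ is locally close to that of
$$\operatorname{diag}(h_j\colon|h_j|\le\tau^{30})+\tau X-Z_1,\qquad Z_1=\tau^2\sum_{|h_j|>\tau^{30}}h_j^{-1}.\tag{6.7}$$
The shift $Z_1$ is a scalar with $|Z_1|\lesssim\tau^2$. By (6.6), the matrix in (6.7) has dimension $N=(2+o(1))\tau^{30}$.

*Step 3: universality.* Write (6.7) as $N(V+\sqrt{t/N}\,X-x)$, where
$$V=\operatorname{diag}(h_j/N),\qquad t=\tau^2/N\asymp N^{-14/15},\qquad x=Z_1/N.$$
By (6.6), the spectral distribution of $V$ is asymptotically uniform on $[-1/2,1/2]$, down to the scale $g=\tau^{3/2}/N\asymp N^{-19/20}$. Theorem 6.2 therefore applies with $\ell=N^{-1/4}$.

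It remains to identify the density. By [Bi], $\varrho_t(x)=\eta_*/(\pi t)$, where
$$\eta_*=\inf\Big\{\eta>0\colon\frac tN\operatorname{Im}\operatorname{tr}(V-x'-i\eta)^{-1}\le\eta\Big\}$$
for some $x'$ with $|x'-x|\le\sqrt t$. For $\eta\asymp t$, (6.6) shows that the left-hand side of the inequality is $(\pi+o(1))t$. Its ratio to $\eta$ is decreasing in $\eta$, so $\eta_*=(\pi+o(1))t$ and $\varrho_t(x)\to1$.

Thus the spectrum of (6.7) converges in law to $\mathrm{Sine}_\beta$. This holds along every sequence of conditioned values from events whose probability tends to one, so the conditioning can be removed. Steps 1 and 2 and (6.1) complete the proof. ∎

### 6.4 Proof of Theorem 1.3(ii)

Let $\varphi$ be a normalised eigenfunction with $|s_j|\le1/\varepsilon$, and let $y$ be the vector from Lemma 3.1. Let $A$ be as in Section 6.1. By Lemmas 5.2(ii) and 5.1, with probability tending to one,
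$$y_S^*(|A|+1)y_S\le C,\qquad\sum_{p\in\mathcal P}(|D_p|+\sigma^5)|y_p|^2\lesssim\sigma^5.\tag{6.8}$$
When $\|A-\mathcal H\|\le1$, we have $\mathcal H^2\le2A^2+2$. Operator monotonicity of the square root then gives $|\mathcal H|+1\le C(|A|+1)$. The Cauchy–Schwarz inequality and (6.5) yield
$$|y_p|^2\le CY_{pp}\lesssim\tau\sigma^{-2},\qquad p\in S.$$
For $\beta=1$, returning from the real basis to the plane waves costs at most a factor two.

The second bound in (6.8) gives $|y_p|^2\lesssim\sigma^{-25}$ for $p\notin S$. It also gives $\sum_p|y_p|\lesssim\sigma^{5/2}$, so the error in (3.2) is much smaller than $\sigma^{-1}$. We conclude that
$$\max_p|(e_p,\varphi)|^2\lesssim\sigma^{-2+\kappa}.$$
Since $\sigma^{-2}=n^{d-2\alpha}$ and $\kappa$ can be taken arbitrarily small, the proof of Theorem 1.3 is complete. ∎
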